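\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\PP}{\mathbb P}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title{Diophantine spectra and the lifespan of the Kirchhoff equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the eigenvalue problem $-\Delta u=\lambda\rho u$ on a compact Riemannian manifold, with or without boundary. Baire category arguments show that spectra of this kind are generically free of integer relations, but they do not estimate the resulting small divisors. We prove that for almost every density $\rho$ of class $C^k$, and for every $r$, all non-trivial integer combinations of $r$ eigenvalues, or of their square roots, obey a polynomial lower bound. No assumption is made on the dimension or the geometry. As an application we obtain almost global existence for the Kirchhoff equation on any smooth bounded domain with almost any density: for each $K$, all sufficiently regular data of size $\eps$ give solutions that live for time $\eps^{-K}$.
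\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a smooth, compact, connected Riemannian manifold of dimension $d\geq1$, possibly with smooth boundary. For a positive continuous function $\rho$, let $0<\lambda_1\leq\lambda_2\leq\dotsb$ be the non-zero eigenvalues of
\begin{equation}\label{eig}
-\Delta u=\lambda\rho u,\qquad u|_{\partial M}=0.
\end{equation}
The numbers $\omega_j=\lambda_j^{1/2}$ are the frequencies of a membrane of density $\rho$. Perturbation theory for nonlinear vibrations requires division by the combinations
\begin{equation}\label{div}
a_1\omega_{j_1}+\dots+a_r\omega_{j_r},\qquad a_i\in\mathbb Z.
\end{equation}
We study whether, for a typical membrane, these divisors are bounded below by a power of the largest index.

The qualitative question is well understood. Generic simplicity of the spectrum goes back to Albert \cite{Alb} and Uhlenbeck \cite{Uhl}. Generic rational independence was proved by Privat and Sigalotti \cite{PS} for perturbations of the domain, by Mason and Sigalotti \cite{MS} for potentials, and by Chitour, Kateb and Long \cite{CKL} for the Stokes operator. These proofs use Baire's theorem and give no lower bound.

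Polynomial bounds are known when one can see how each frequency depends on the parameters. This is the case for potentials in one dimension and for Fourier multipliers on tori \cite{Bou,BG}, and for the Klein--Gordon mass on spheres \cite{DS}. On a general manifold, Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} work instead with a weaker non-resonance condition, which allows resonances within clusters of frequencies. The difficulty in dimension $d\geq2$ is that the gradient of \eqref{div} is a linear combination of squares of eigenfunctions, and these squares may be linearly dependent. Even the spacing of two eigenvalues is delicate; see Dietlein and Elgart \cite{DE} for random Schr\"odinger operators.

Our main result gives polynomial bounds of every order on every manifold. The words ``almost every'' refer to prevalence \cite{HSY}. More precisely, we fix a Gaussian field $X$ with values in $C^k(M)$, and prove for every $\rho_0\in C^k(M)$ that the conclusion holds for $\rho=\rho_0+X$, almost surely on the event that this function is positive.

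\begin{theorem}\label{main}
For integers $k\geq0$ and $r\geq1$ there is $\tau=\tau(d,k,r)$ with the following property. For almost every positive $\rho\in C^k(M)$ there is $c>0$ such that
\[
\bigl|a_1\lambda_{j_1}^\alpha+\dots+a_r\lambda_{j_r}^\alpha\bigr|\geq c\,n^{-\tau},\qquad\alpha\in\{\tfrac12,1\},
\]
whenever $1\leq j_1<\dots<j_r\leq n$ and $a\in\mathbb Z^r\setminus\{0\}$ satisfies $\max|a_i|\leq n$.
\end{theorem}

The proof does not require the gradient to be non-zero. We differentiate up to $r$ times in rapidly oscillating directions. The frequencies of these directions sum to zero, while no proper subsum vanishes. Each further differentiation then multiplies the contribution of the $j$th eigenfunction by $\lambda_j$, and a Vandermonde determinant shows that one of the derivatives is not too small.

We apply Theorem~\ref{main} to the Kirchhoff equation
\begin{equation}\label{kir}
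\rho\,u_{tt}=\Bigl(1+\int_M|\nabla u|^2\Bigr)\Delta u,\qquad u|_{\partial M}=0.
\end{equation}
If $M$ has no boundary we take $\int\rho u=0$. Write $u=\sum q_j(t)u_j$, where the $u_j$ are real eigenfunctions of \eqref{eig}, orthonormal in $L^2(\rho)$, and put
\[
E_j=\lambda_jq_j^2+(q_j')^2,\qquad\norm{(u,u_t)}_s^2=\sum_{j\geq1}\lambda_j^sE_j.
\]
This is the Sobolev scale of the operator $-\rho^{-1}\Delta$.

Analytic data give global solutions \cite{Poh}, but global existence for small Sobolev data on a bounded domain is a long-standing problem; see \cite{Lio,BH1}. The local theory \cite{AP} gives a lifespan of order $\eps^{-2}$ for data of size $\eps$. On the standard torus with $\rho=1$, Baldi and Haus reached $\eps^{-4}$ for all small data \cite{BH1} and $\eps^{-6}$ for non-resonant data \cite{BH2}. For the homogeneous string, Liu and Xiang \cite{LX} reached arbitrary powers for most small data. We obtain arbitrary powers for all small data, in any geometry.

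\begin{theorem}\label{life}
For integers $k\geq0$ and $K\geq1$ there is $s=s(d,k,K)\geq1$ such that the following holds for almost every positive $\rho\in C^k(M)$. There are $\eps_0,C>0$ such that all initial data with $\norm{(u,u_t)(0)}_s=\eps\leq\eps_0$ give a unique solution of \eqref{kir} on $|t|\leq\eps^{-K}$, continuous in $\norm{\cdot}_s$. On this interval,
\begin{equation}\label{actions}
|E_j(t)-E_j(0)|\leq C\eps E_j(0),\qquad j\geq1.
\end{equation}
\end{theorem}

Both theorems are proved in Section 2. In Section 3 we restate them for metrics on surfaces and discuss their limits.

\subsection*{Notation}
Integrals over $M$ use the Riemannian volume, and pairings $\int fg$ are bilinear. An unmarked norm is that of $L^2(M)$, or the corresponding operator norm. We write $L=-\Delta$ with Dirichlet conditions, $G=(L+1)^{-1}$, and $\jb\zeta=(1+|\zeta|^2)^{1/2}$. The relation $A\preceq B$ means $|A|\leq Cn^{C}B$. Here and below, \emph{exponents} depend only on $d,k,r$. Multiplicative constants may also depend on $M$ and on upper and lower bounds for $\rho$.

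\section{Proof of the main results}
Let $\psi_1,\psi_2,\dots$ be a real orthonormal basis of Neumann eigenfunctions of $M$, in order of increasing eigenvalue. Set
\[
X=\sum_{b\geq1}b^{-\gamma}g_b\psi_b,
\]
where the $g_b$ are independent standard Gaussians and $\gamma=\gamma(d,k)$ is so large that $\sum b^{-\gamma}\norm{\psi_b}_{C^k}<\infty$. Fix $\rho_0$, and let $\PP$ be the law of $\rho_0+X$. For real $v$ put $\norm v_*^2=\sum b^{2\gamma}(\int v\psi_b)^2$. If $v$ is smooth and supported in the interior, this norm is controlled by finitely many derivatives of $v$.

If $0<\norm v_*<\infty$, then $X=X'+gv/\norm v_*$, with $g$ a standard Gaussian independent of $X'$. Hence, for Borel sets $\mathcal E$,
\begin{equation}\label{lines}
\PP(\mathcal E)\leq\norm v_*\,\sup_\rho\bigl|\{t\in\mathbb R:\rho+tv\in\mathcal E\}\bigr|.
\end{equation}
It suffices to prove Theorem~\ref{main} on each of the convex sets
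\[
\cK=\{\rho:B^{-1}\leq\rho\leq B\},\qquad B=2,3,\dots.
\]
On $\cK$, the min--max principle and elliptic regularity give
\begin{equation}\label{basic}
\lambda_j\asymp j^{2/d},\qquad\norm{u_j}_\infty+\norm{u_j}_{H^2}\leq Cj^C.
\end{equation}

We first separate the eigenvalues, so that they can be differentiated.

\begin{lemma}\label{gap}
For $j\geq1$ and $\delta>0$,
\[
\PP(\rho\in\cK,\ \lambda_{j+1}-\lambda_j\leq\delta)\leq Cj^C\delta.
\]
\end{lemma}
\begin{proof}
Let $\mathcal H=H_0^1(M)$ if $M$ has a boundary, and $\mathcal H=H^1(M)/\mathbb R$ otherwise, with the Dirichlet inner product. Let $T_\rho$ be the operator on $\mathcal H$ with quadratic form $\int\rho u^2$ in the first case and $\min_{c\in\mathbb R}\int\rho(u-c)^2$ in the second. Its eigenvalues are $1/\lambda_i$, with orthonormal eigenvectors $e_i=u_i/\omega_i$. On the set $(2B)^{-1}\leq\rho\leq2B$, the first two derivatives of $\rho\mapsto T_\rho$ with respect to the supremum norm are bounded. The first derivative in the direction $v$ has matrix $(\int ve_ie_l)_{i,l}$.

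By \eqref{basic}, the function $f=(e_j+ie_{j+1})^2$ satisfies $\norm f\geq cj^{-C}$ and $\norm f_{H^1}\leq Cj^C$. Expanding it in the basis $\psi_b$, we find $b\leq Cj^C$ such that $v=\psi_b/\norm{\psi_b}_\infty$ satisfies
\begin{equation}\label{split}
\Bigl|\int fv\Bigr|\geq\eta:=cj^{-C}.
\end{equation}
The left-hand side is the difference between the two eigenvalues of the matrix $(\int ve_ie_l)_{i,l\in\{j,j+1\}}$.

Fix $b$ and a line $\rho+tv$ with $\rho\in\cK$. It meets $\cK$ for $t$ in an interval $I$ of length at most $B$. Let $S_0(t)$ be the sum of the $j$ largest eigenvalues of $T_{\rho+tv}$. By Ky Fan's principle, $S_0(t)$ is the maximum of $\sum_{i\leq j}(T_{\rho+tv}f_i,f_i)$ over orthonormal $j$-tuples. Choose $C_0$ so that $2C_0$ bounds the second derivative of $T_{\rho+tv}$. Then $S(t)=S_0(t)+C_0jt^2$ is convex and $Cj$-Lipschitz on the $(2B)^{-1}$-neighbourhood of $I$.

Call $t\in I$ bad if $\lambda_{j+1}-\lambda_j\leq\delta$ and \eqref{split} holds at $\rho+tv$ for some choice of eigenvectors. At a bad point, let $f_\pm$ be orthonormal eigenvectors of the above $2\times2$ matrix, with $f_+$ belonging to the larger eigenvalue. Testing $S_0(t\pm h)$ with $e_1,\dots,e_{j-1},f_\pm$ gives
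\[
S(t+h)-2S(t)+S(t-h)\geq\eta h-(\lambda_j^{-1}-\lambda_{j+1}^{-1})\geq\eta h-C_1\delta.
\]
Take $h=2C_1\delta/\eta$. We may assume $h\leq(2B)^{-1}$, since otherwise the lemma is trivial. The second difference on the left is non-negative on $I$, and its integral over $I$ is at most $Cjh^2$. The bad points therefore have measure at most $Cj\delta/\eta^2$. Now apply \eqref{lines} and sum over $b$.
\end{proof}

By Lemma~\ref{gap} we can fix $\kappa=\kappa(d,k)$ such that the sets
\[
\cK_n=\{\rho\in\cK:\lambda_{j+1}-\lambda_j\geq n^{-\kappa}\text{ for }1\leq j\leq n\}
\]
satisfy $\PP(\cK\setminus\cK_n)\leq Cn^{-2}$. From now on $n$ is large. By analytic perturbation theory \cite[Ch.~VII]{Kat}, the functions $\lambda_j^\alpha$, $j\leq n$, extend holomorphically to a complex ball of radius $n^{-C}$ in $C(M)$ about each point of $\cK_n$, and are $\preceq1$ there.

We next choose cutoffs. By \eqref{basic}, a boundary strip of width $n^{-C}$ carries at most half of $\int u_j^2$, for all $j\leq n$ and $\rho\in\cK$. Multiply fixed cutoffs in coordinate charts by a cutoff to the complement of such a strip. This gives a family $\mathcal X_n$ of boundedly many smooth functions $0\leq\chi\leq1$ such that
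\begin{equation}\label{mass}
\max_{\chi\in\mathcal X_n}\int\chi^ru_j^2\geq c,\qquad j\leq n,\quad\rho\in\cK.
\end{equation}
Each $\chi$ has a companion $\tilde\chi$, equal to $1$ on $\operatorname{supp}\chi$ and supported in the interior of $M$ within one chart. Derivatives of $\chi$ and $\tilde\chi$ of any fixed order are $\preceq1$.

Fix $\chi$, let $x_1$ be the first coordinate in its chart, and let $\xi\geq2$ be a parameter. Constants in the next two lemmas are independent of $\xi$. Put $\theta=1/(3r)$.

\begin{lemma}\label{chain}
Let $1\leq q\leq r$ and $\Phi_i=\phi_ie^{il_i\xi x_1}$ for $1\leq i\leq q$. Here the $l_i$ are integers with $|l_i|\leq r$, and the $\phi_i$ are smooth functions supported in $\operatorname{supp}\chi$ whose derivatives of each fixed order are $\preceq1$. Put $p_0=0$ and $p_i=l_1+\dots+l_i$. For $\norm f,\norm{f'}\leq1$ let
\[
\Lambda=\int(Gf')\,\Phi_qG\Phi_{q-1}\cdots G\Phi_1Gf.
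\]
\begin{enumerate}[(a)]
\item If $p_0,\dots,p_q$ are distinct, then $\Lambda\preceq\xi^{-2q}$.
\item If $p_0,\dots,p_{q-1}$ are distinct and $p_q=0$, then
\[
\Lambda-\frac{\xi^{-2(q-1)}}{(p_1\cdots p_{q-1})^2}\int\frac{\phi_1\cdots\phi_q}{|dx_1|^{2(q-1)}}\,(Gf)(Gf')\preceq\xi^{-2(q-1)-\theta}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In the chart, $P=\tilde\chi G\tilde\chi$ is a compactly supported pseudodifferential operator of order $-2$, with principal symbol $\tilde\chi(x)^2|\zeta|_x^{-2}$. Each fixed symbol seminorm is $\preceq1$, and the same holds for the remainder of order $-3$. To see this when there is a boundary, compare $G$ with the resolvent of a closed manifold containing $M$. The difference is bounded on $L^2(M)$, and its kernel is annihilated by $1-\Delta$ in both variables. Interior estimates bound the derivatives of this kernel by negative powers of the distance to $\partial M$.

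Say that an operator on $\mathbb R^d$ has \emph{weight} $m$ if its kernel on the Fourier side is $\preceq m(\zeta)\jb{\zeta'-\zeta}^{-A}$ for each fixed $A$. Only values of $A$ bounded in terms of $d$ and $r$ will be needed. All our weights satisfy $m(\zeta')\leq Cm(\zeta)\jb{\zeta'-\zeta}^C$ uniformly in $\xi$, so weights multiply under composition.

Multiplication by $\phi_i$ has weight $1$. With $\mathbf e=(1,0,\dots,0)$, the operator $P_p=e^{-ip\xi x_1}Pe^{ip\xi x_1}$ has weight $\jb{\zeta+p\xi\mathbf e}^{-2}$. Let $w=\tilde\chi Gf$, and let $w'$ be $\tilde\chi Gf'$ multiplied by the volume density. Both have $H^2(\mathbb R^d)$ norm $\preceq1$, and
\[
\Lambda=\int_{\mathbb R^d}e^{ip_q\xi x_1}w'\,Zw\,dx,\qquad Z=\phi_qP_{p_{q-1}}\phi_{q-1}\cdots P_{p_1}\phi_1.
\]
The operator $Z$ has weight $\prod_{i=1}^{q-1}\jb{\zeta+p_i\xi\mathbf e}^{-2}$, so Schur's test gives
\[
\Lambda\preceq\sup_\zeta\prod_{i=0}^{q}\jb{\zeta+p_i\xi\mathbf e}^{-2}.
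\]
If the $p_i$ are distinct, at most one of the numbers $|\zeta+p_i\xi\mathbf e|$ is less than $\xi/2$. This proves (a).

In case (b), the same observation for $p_0,\dots,p_{q-1}$ shows that $Z$ has weight $\xi^{-2(q-1)}\jb\zeta^2$. Let $Z_0$ be the multiplication operator obtained from $Z$ by replacing each $P_p$ with $\tilde\chi^2(p\xi|dx_1|)^{-2}$. For $p\neq0$, the error in one such replacement has weight $\xi^{-3}\jb\zeta^3$. This follows from the symbol expansion if $|\zeta|\leq\xi/2$, and from the boundedness of the symbols otherwise. Hence $Z-Z_0$ has weight
\[
\xi^{-2(q-1)}\min\bigl(\jb\zeta^2,\ \xi^{-1}\jb\zeta^{3q}\bigr)\leq\xi^{-2(q-1)-\theta}\jb\zeta^4.
\]
Pairing with $w,w'\in H^2$ proves (b).
\end{proof}

The next lemma is the main step. The density $\rho$ enters its proof only through bounded operators placed between two copies of $G$. For this reason the order of differentiation is not limited by the smoothness of $\rho$.

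\begin{lemma}\label{der}
Let $\rho\in\cK_n$, $j\leq n$ and $0\leq m<r$, and put
\[
W=\chi e^{i\xi x_1},\qquad V=\chi^{r-m}|dx_1|^{2m}e^{-im\xi x_1}.
\]
The coefficient of $t^mt'$ in the Taylor series of $\lambda_j(\rho+tW+t'V)^\alpha$ is
\[
-\alpha c_m\,\xi^{-2m}\lambda_j^{m+\alpha}\int\chi^ru_j^2,\qquad c_m=\sum_{a+b=m}\frac1{(a!\,b!)^2},
\]
up to an error $\preceq\xi^{-2m-\theta}$.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_j$, $u=u_j$ and $h=1+\lambda\rho$, so that $u=G(hu)$. Let
\[
Rf=\sum_{i\neq j}\frac{u_i}{\lambda_i-\lambda}\int u_if,\qquad\Pi f=\rho u\int uf,
\]
where the sum includes the constant eigenfunction if $M$ is closed. Since $\rho\in\cK_n$, we have $\norm R\preceq1$. The identity $(L-\lambda\rho)R=I-\Pi$ and its transpose give
\[
R=G(I-\Pi+hR),\qquad R=(I-\Pi^{\mathsf t}+Rh)G.
\]
Also $\Pi=\Pi hG$, because $u=G(hu)$. Substituting these two expressions into the first identity yields
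\begin{equation}\label{res}
R=G+G\Theta G,\qquad\Theta=-\Pi h+h(I-\Pi^{\mathsf t}+Rh),\qquad\norm\Theta\preceq1.
\end{equation}

Let $\lambda(t)=\sum\mu_pt^p$ and $y(t)=\sum y_pt^p$ be the eigenvalue and eigenfunction for $\rho+tW$, normalized by $\int\rho uy(t)=1$. Thus $\mu_0=\lambda$ and $y_0=u$. From
\[
(L-\lambda\rho)y(t)=t\lambda(t)Wy(t)+(\lambda(t)-\lambda)\rho y(t)
\]
we obtain, for $p\geq1$,
\begin{equation}\label{rec}
\begin{aligned}
\mu_p&=-\sum_{l=0}^{p-1}\mu_l\int hu\,GWy_{p-1-l},\\
y_p&=\sum_{l=0}^{p-1}\mu_lRWy_{p-1-l}+\sum_{l=1}^{p-1}\mu_lR\rho y_{p-l}.
\end{aligned}
\end{equation}

For $p\leq m$, let $\cU_p$ be the class of functions of the form
\[
\sum_{l=0}^p(GW)^lGf_l,\qquad\norm{f_l}\preceq\xi^{-2(p-l)},
\]
and let $\cU_p'$ be the subclass with $f_p=0$. By Lemma~\ref{chain}(a), elements of $\cU_p$ have norm $\preceq\xi^{-2p}$. The operator $GW$ maps $\cU_{p-1}$ to $\cU_p$ and $\cU_{p-1}'$ to $\cU_p'$. For $p\geq1$, the class $\cU_p'$ contains $\xi^{-2l}\cU_{p-l}$ when $1\leq l\leq p$, and it contains $Gf$ when $\norm f\preceq\xi^{-2p}$. We claim that
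\begin{equation}\label{ind}
\mu_p\preceq\xi^{-2p},\qquad y_p-\lambda^p(GW)^pu\in\cU_p',\qquad0\leq p\leq m.
\end{equation}
This is clear for $p=0$. Assume it for smaller indices. The first line of \eqref{rec} gives the bound for $\mu_p$. After inserting \eqref{res} in the second line, every term except $\lambda GWy_{p-1}$ lies in $\cU_p'$. This proves \eqref{ind}.

Differentiating the eigenvalue equation in $t'$ and pairing with $y(t)$ gives
\begin{equation}\label{hf}
\frac{\partial}{\partial t'}\Big|_{t'=0}\lambda_j(\rho+tW+t'V)^\alpha=-\frac{\alpha\lambda(t)^\alpha}{\int(\rho+tW)y(t)^2}\int Vy(t)^2.
\end{equation}
By \eqref{ind} and Lemma~\ref{chain}(a), the coefficient of $t^p$ in the denominator is $\preceq\xi^{-2p}$, and the constant term is $1$. The fraction therefore has constant term $\alpha\lambda^\alpha$, and its coefficient of $t^p$ is $\preceq\xi^{-2p}$.

It remains to expand $\int Vy(t)^2$. Its coefficients are sums of integrals
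\[
\int V\cdot(GW)^aGf'\cdot(GW)^bGf,\qquad a+b\leq m.
\]
Such an integral has the form in Lemma~\ref{chain}, with $q=a+b+1$ and partial sums
\[
0,1,\dots,b,\quad b-m,\ b-m+1,\dots,b-m+a.
\]
If $a+b<m$ these are distinct, and the integral is $\preceq\xi^{-2(a+b+1)}\norm f\norm{f'}$. Such terms contribute $\preceq\xi^{-2p-2}$ to the coefficient of $t^p$, for $p\leq m$. By \eqref{ind}, the only other terms occur for $p=m$, and they are
\[
\lambda^m\sum_{a+b=m}\int V\cdot(GW)^au\cdot(GW)^bu.
\]
By Lemma~\ref{chain}(b), this equals $c_m\lambda^m\xi^{-2m}\int\chi^ru^2$ up to an error $\preceq\xi^{-2m-\theta}$. Inserting these estimates in \eqref{hf} completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Fix $\alpha$, the indices $j_i$ and the coefficients $a_i$, and let $F(\rho)=\sum a_i\lambda_{j_i}^\alpha$. Choose $i_0$ with $a_{i_0}\neq0$. Given $\rho\in\cK_n$, use \eqref{mass} to select $\chi$ such that the numbers
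\[
b_i=a_i\lambda_{j_i}^\alpha\int\chi^ru_{j_i}^2
\]
satisfy $|b_{i_0}|\geq c$. The $\lambda_{j_i}$ are $n^{-\kappa}$-separated. Hence the polynomial of degree $r-1$ which equals $1$ at $\lambda_{j_{i_0}}$ and vanishes at the other $\lambda_{j_i}$ has coefficients $\preceq1$. It follows that
\[
\max_{0\leq m<r}\Bigl|\sum_{i=1}^rb_i\lambda_{j_i}^m\Bigr|\geq n^{-C}.
\]
Take $\xi$ to be a fixed power of $n$, so large that the errors in Lemma~\ref{der} are negligible in comparison. Then, for some $m<r$, the derivative of $F$ taken $m$ times along $W$ and once along $V$ has modulus at least $n^{-C}$.

Split $W$ and $V$ into real and imaginary parts and apply the polarization identity. We obtain $1\leq q\leq r$ and a real function $v$ such that
\begin{equation}\label{big}
|\partial_v^qF(\rho)|\geq n^{-C_2}.
\end{equation}
Here $v$ is a signed sum of at most $r$ of those real and imaginary parts. It therefore belongs to a list of bounded length that does not depend on $\rho$. Every member of the list satisfies $\norm v_\infty\leq C$ and $\norm v_*\preceq1$. By Cauchy's estimates, \eqref{big} also forces $\norm v_\infty\geq n^{-C}$.

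Fix $v$, $q$ and a line parallel to $v$. Its intersection with $\cK$ has parameter length $\preceq1$. Cauchy's estimate for the derivative of order $q+1$ shows that each point of $\cK_n$ satisfying \eqref{big} is the centre of an interval of length $n^{-C}$ on which $F$ is analytic and $|\partial_v^qF|\geq n^{-C_2}/2$. Polynomially many of these intervals cover all such points of the line.

We now use the standard sublevel estimate: if a real function $f$ satisfies $|f^{(q)}|\geq\eta$ on an interval, then $|f|\leq\delta$ on a subset of measure at most $C_q(\delta/\eta)^{1/q}$; see \cite{CCW}. Summing over the intervals, applying \eqref{lines}, and then summing over $v$ and $q$, we find that
\[
\PP(\rho\in\cK_n,\ |F(\rho)|\leq\delta)\preceq\delta^{1/r},\qquad0<\delta<1.
\]

For each $n$ there are at most $(3n)^{2r}$ functions $F$. Take $\delta=n^{-\tau}$ with $\tau=\tau(d,k,r)$ large, and recall that $\PP(\cK\setminus\cK_n)\leq Cn^{-2}$. By the Borel--Cantelli lemma, almost every $\rho\in\cK$ satisfies $|F(\rho)|>n^{-\tau}$ for all these $F$ and all large $n$. In particular no combination vanishes, so the finitely many remaining values of $n$ are absorbed in the constant $c$.
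\end{proof}

For Theorem~\ref{life} we construct an approximate first integral for each mode, by the classical normal form procedure for reversible systems. The preliminary diagonalization is similar to the one in \cite{BH1}.

\begin{proof}[\textbf{Proof of Theorem~\ref{life}}]
Let $\rho$ satisfy Theorem~\ref{main} for every $r$. In this proof exponents depend only on $d,k,K$, while multiplicative constants may depend on $\rho$ and $s$. Equation \eqref{kir} reads
\[
q_j''+c^2\omega_j^2q_j=0,\qquad c=c(t)=\Bigl(1+\sum\omega_j^2q_j^2\Bigr)^{1/2}.
\]
Suppose first that the data involve finitely many modes. The other modes remain zero, and conservation of energy makes the solution global. We work on the largest interval about $0$ on which $|t|\leq\eps^{-K}$ and $\norm{(u,u_t)}_s\leq2\eps$. There $c=1+O(\eps^2)$.

Put $z_j=(c\omega_j)^{1/2}q_j+i(c\omega_j)^{-1/2}q_j'$, so that $\omega_j|z_j|^2=(1+O(\eps^2))E_j$. In the time variable $\sigma$ defined by $d\sigma=c\,dt$, the equations become
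\[
\frac{dz_j}{d\sigma}=-i\omega_jz_j+b\,\bar z_j,\qquad b=\frac{c'}{2c^2}.
\]
Let $Y=\sum\omega_j^2\Im(z_j^2)$ and $Q=\sum\omega_j(\Re z_j)^2$. Then $2cc'=Y$ and $c^3-c=Q$. Hence $b=Y/(4c^3)=Yg(Q)$, with $g$ analytic near $0$.

Let $N\geq1$. Restrict the sums $Y$ and $Q$ to $\omega_j\leq N$, and replace $g$ by its Taylor polynomial of degree $K-1$. This turns $b$ into a polynomial $\beta=\beta_1+\dots+\beta_K$, where $\beta_l$ is homogeneous of degree $2l$. Along the solution,
\begin{equation}\label{trunc}
|\beta_l|\leq C\eps^{2l},\qquad|b-\beta|\leq C\bigl(\eps^{2K+2}+\eps^2N^{1-2s}\bigr).
\end{equation}

On polynomials in $z,\bar z$ we have $d/d\sigma=D_0+bD_1$, where
\[
D_0=-i\sum_l\omega_l(z_l\partial_{z_l}-\bar z_l\partial_{\bar z_l}),\qquad D_1=\sum_l(\bar z_l\partial_{z_l}+z_l\partial_{\bar z_l}).
\]
Call a polynomial even or odd according to its parity under the interchange of all $z_l$ with $\bar z_l$, the coefficients being left unchanged. The $\beta_l$ are odd, $D_1$ preserves parity, and $D_0$ reverses it. Both operators preserve the degree in each pair $(z_l,\bar z_l)$.

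Fix any $j$, and put $J_0=z_j\bar z_j$. We construct even homogeneous polynomials $J_p$ of degree $2p+2$, depending on the mode $j$ and the modes with $\omega_l\leq N$, by solving
\begin{equation}\label{hom}
D_0J_p=-\sum_{l=1}^p\beta_lD_1J_{p-l},\qquad1\leq p\leq K.
\end{equation}
The right-hand side is odd, so none of its monomials is a product of factors $z_l\bar z_l$. Each of its monomials is thus an eigenvector of $D_0$ with eigenvalue $-i\sum a_l\omega_l$, where $0<\sum|a_l|\leq2K+2$. If $a_j\neq0$ and $\omega_j>(2K+2)N$, this eigenvalue has modulus at least $N$. Otherwise all indices involved are $O(N^d)$, and Theorem~\ref{main} bounds its modulus below by a constant times $N^{-C}$.

We can therefore solve \eqref{hom} one monomial at a time. The sum of the moduli of the coefficients of $J_p$ is at most $CN^{C_3}$, uniformly in $j$, where $C_3=C_3(d,k,K)\geq1$. By induction, every monomial of $J_p$ has degree at least $2$ in $(z_j,\bar z_j)$. Since all $|z_l|\leq C\eps$,
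\[
|J_p|+|D_1J_p|\leq CN^{C_3}\eps^{2p}|z_j|^2.
\]

Choose $N=\eps^{-1/C_3}$ and $s=KC_3+1$, and let $J=J_0+\dots+J_K$. Then $J=(1+O(\eps))|z_j|^2$ and $|D_1J|\leq C|z_j|^2$. By \eqref{trunc} and \eqref{hom},
\[
\Bigl|\frac{dJ}{d\sigma}\Bigr|=\Bigl|\sum_{\substack{1\leq l,p\leq K\\l+p>K}}\beta_lD_1J_p+(b-\beta)D_1J\Bigr|\leq C\eps^{2K+1}J.
\]
Gronwall's inequality gives \eqref{actions} on our interval, uniformly in $j$. For small $\eps$ it follows that $\norm{(u,u_t)}_s\leq3\eps/2$ there, so the interval is all of $|t|\leq\eps^{-K}$.

For general data, apply this result to their truncations. Each $q_j$ is then uniformly bounded in $C^2$, and the bounds $E_j(t)\leq2E_j(0)$ control the tails of all the sums uniformly. A subsequence therefore converges in $\norm\cdot_s$, uniformly in time, to a solution satisfying \eqref{actions}. Uniqueness holds for $s\geq1/2$ by the local theory \cite{AP}.
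\end{proof}

\section{Further discussion}
\subsection*{Metrics on surfaces}
If $d=2$ and $g$ is the metric of $M$, then $\rho^{-1}\Delta_g$ is the Laplacian of the metric $\rho g$, and the two metrics have the same Dirichlet integral. Theorem~\ref{main} thus says that, in each smooth conformal class, almost every $C^k$ metric has a Laplace spectrum that is polynomially non-resonant to all orders. Likewise, Theorem~\ref{life} applies to the usual Kirchhoff equation, with constant density, on almost every such surface.

\subsection*{The exponent}
The exponent $\tau$ must grow with $r$. For fixed indices there are more than $n^r$ combinations with $0\leq a_i\leq n$, and they lie in an interval of length $O(n)$. The pigeonhole principle gives $\tau\geq r-1$.

The restriction to finite $k$ is also necessary. When $M$ is a circle and $\rho$ is smooth, Liouville's transformation turns \eqref{eig} into Hill's equation with a smooth potential. The gaps $\lambda_{2j}-\lambda_{2j-1}$ then decay faster than any power of $j$ \cite{Hoc}. On the circle, the conclusion of Theorem~\ref{main} with $r=2$ therefore fails for every smooth density.

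\subsection*{What remains open}
The index $s$ in Theorem~\ref{life} may be much larger than $k$. In that range the norm $\norm\cdot_s$ depends on $\rho$, and it is not the standard Sobolev norm. We have not proved global existence for \eqref{kir}, and the theorem makes no claim about a prescribed density such as $\rho=1$. Finally, Lemma~\ref{der} uses the fact that a perturbation of the density enters \eqref{eig} multiplied by $\lambda$. Our proof does not cover perturbations of the potential, of the domain, or of the metric in dimension $d\geq3$.

\begin{thebibliography}{99}
\bibitem{Alb} J. H. Albert, \emph{Genericity of simple eigenvalues for elliptic PDE's}, Proc. Amer. Math. Soc. \textbf{48} (1975), 413--418.
\bibitem{AP} A. Arosio and S. Panizzi, \emph{On the well-posedness of the Kirchhoff string}, Trans. Amer. Math. Soc. \textbf{348} (1996), 305--330.
\bibitem{BH1} P. Baldi and E. Haus, \emph{On the existence time for the Kirchhoff equation with periodic boundary conditions}, Nonlinearity \textbf{33} (2020), 196--223.
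\bibitem{BH2} P. Baldi and E. Haus, \emph{Longer lifespan for many solutions of the Kirchhoff equation}, SIAM J. Math. Anal. \textbf{54} (2022), 306--342.
\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert, and R. Imekraz, \emph{Almost global existence for Hamiltonian PDEs on compact manifolds}, preprint, 2025.
\bibitem{BG} D. Bambusi and B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. \textbf{135} (2006), 507--567.
\bibitem{Bou} J. Bourgain, \emph{Construction of approximative and almost periodic solutions of perturbed linear Schr\"odinger and wave equations}, Geom. Funct. Anal. \textbf{6} (1996), 201--230.
\bibitem{CCW} A. Carbery, M. Christ, and J. Wright, \emph{Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. \textbf{12} (1999), 981--1015.
\bibitem{CKL} Y. Chitour, D. Kateb, and R. Long, \emph{Generic properties of the spectrum of the Stokes system with Dirichlet boundary condition in $\mathbb R^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 119--167.
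\bibitem{DS} J.-M. Delort and J. Szeftel, \emph{Long-time existence for small data nonlinear Klein--Gordon equations on tori and spheres}, Int. Math. Res. Not. (2004), no. 37, 1897--1966.
\bibitem{DE} A. Dietlein and A. Elgart, \emph{Level spacing and Poisson statistics for continuum random Schr\"odinger operators}, J. Eur. Math. Soc. \textbf{23} (2021), 1257--1293.
\bibitem{Hoc} H. Hochstadt, \emph{Estimates on the stability intervals for Hill's equation}, Proc. Amer. Math. Soc. \textbf{14} (1963), 930--932.
\bibitem{HSY} B. R. Hunt, T. Sauer, and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.
\bibitem{Kat} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.
\bibitem{Lio} J.-L. Lions, \emph{On some questions in boundary value problems of mathematical physics}, North-Holland Math. Stud., vol. 30, 1978, pp. 284--346.
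\bibitem{LX} J. Liu and D. Xiang, \emph{Almost global solutions of Kirchhoff equation}, preprint, 2025.
\bibitem{MS} P. Mason and M. Sigalotti, \emph{Generic controllability properties for the bilinear Schr\"odinger equation}, Comm. Partial Differential Equations \textbf{35} (2010), 685--706.
\bibitem{Poh} S. I. Pohozaev, \emph{On a class of quasilinear hyperbolic equations}, Mat. Sb. \textbf{96} (1975), 152--166.
\bibitem{PS} Y. Privat and M. Sigalotti, \emph{The squares of the Laplacian--Dirichlet eigenfunctions are generically linearly independent}, ESAIM Control Optim. Calc. Var. \textbf{16} (2010), 794--805.
\bibitem{Uhl} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. \textbf{98} (1976), 1059--1078.
\end{thebibliography}
\end{document}
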